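# Groups of type E₈ with trivial Rost invariant and 5-fold Pfister forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a group of type $E_8$ whose Rost invariant has trivial 2-primary part. In characteristic 0, Semenov attached to $G$ a class $u(G)\in H^5(k,\mathbb Z/2)$ that vanishes exactly when $G$ is split by an extension of odd degree. We prove that $u(G)$ is always a symbol, and that it determines $G$ up to extensions of odd degree. More precisely, over a field of any characteristic, such groups are classified up to odd degree extensions by 5-fold Pfister forms. For groups split by a Galois extension of 2-power degree, the classification holds over the base field itself.

## 1. Introduction

For a group $G$ of type $E_8$ over a field $k$, let $r(G)\in H^3(k,\mathbb Q/\mathbb Z(2))$ be the Rost invariant of the corresponding torsor under the split group. Unless stated otherwise, Pfister forms are quadratic, so a 5-fold Pfister form has dimension 32.

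### Previous results

Suppose that $\operatorname{char}k=0$ and that $r(G)$ has odd order. Semenov [S, Theorem 8.7] constructed $u(G)\in H^5(k,\mathbb Z/2)$ such that, for every field extension $M/k$,

$$u(G)_M=0\iff G_M\text{ is split by an extension of }M\text{ of odd degree}.\tag{1.1}$$

He deduced a positive answer to a question of Serre: the compact $E_8$ over $\mathbb Q$ splits over $M$ if and only if the sum of 32 squares is hyperbolic over $M$. The "if" part is due to Rost. The construction of $u$ uses motivic cohomology operations, algebraic cobordism and resolution of singularities, and it gives no formula for $u(G)$.

Garibaldi and Semenov [GS] computed $u$ for groups given by particular constructions, notably the Tits construction and $\mathrm{Spin}_{16}$-torsors. In these cases it is a symbol. That it is always a symbol is the $E_8$ case of a general conjecture recorded in [S, §4] and again in [GHZ, §3]. To my knowledge, this case was open. So were the questions whether $u$ distinguishes nonsplit groups from one another, and whether it exists in every characteristic. The recent paper [GHZ] treats it only in characteristic 0.

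### New results

**Theorem A.** *Let $k$ be any field. To each 5-fold Pfister form $q$ over $k$ one can attach a group $E(q)$ of type $E_8$ with $r(E(q))=0$, compatibly with field extensions, so that the following hold.*

1. *$E(q)\cong E(q')$ if and only if $q\cong q'$. The group $E(q)$ is split if and only if $q$ is hyperbolic.*
2. *Let $G$ be a group of type $E_8$ over $k$ with $r(G)$ of odd order. There is a unique 5-fold Pfister form $q_G$ over $k$ such that $G$ and $E(q_G)$ become isomorphic over an extension of odd degree.*
3. *If moreover $G$ is split by a Galois extension of 2-power degree, then $G\cong E(q_G)$ over $k$.*

**Theorem B.** *Let $G,G'$ be groups of type $E_8$ over any field $k$, with Rost invariants of odd order.*

1. *For every extension $M/k$, the group $G_M$ is split by an extension of odd degree if and only if $(q_G)_M$ is hyperbolic.*
2. *$G$ and $G'$ become isomorphic over an extension of odd degree if and only if $q_G\cong q_{G'}$.*
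3. *If $\operatorname{char}k=0$, then $u(G)=e_5(q_G)$. Thus $u(G)$ is a symbol, and $u(G)=u(G')$ if and only if $G$ and $G'$ become isomorphic over an extension of odd degree.*

The odd degree extension in Theorem A(2) is necessary when $r(G)\neq0$. When $r(G)=0$, I do not know whether it can always be omitted. That would imply Serre's Conjecture II for $E_8$.

The proof rests on Theorem 4.1, which classifies all groups of type $E_8$ split by a separable quadratic extension in terms of hermitian forms of rank 9. This also gives an answer to Serre's question that uses no motives (Remark 4.4). Section 7 determines the Killing form of $G$ and all mod 2 cohomological invariants of these groups.

### Results used

**(R1)** We use standard facts on quadratic forms in all characteristics [EKM, Chapters II–IV].

- Witt cancellation holds for nondegenerate forms of even dimension.
- An anisotropic form stays anisotropic over an extension of odd degree (Springer).
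- An isotropic Pfister form is hyperbolic. A Pfister form $q$ is *round*: $xq\cong q$ for every nonzero value $x$ of $q$.
- If an anisotropic Pfister form $q$ becomes hyperbolic over the function field of a Pfister form $q_1$, then $q\cong\mathfrak b\otimes q_1$ for a bilinear Pfister form $\mathfrak b$. In particular, an $n$-fold Pfister form is determined by the extensions over which it is hyperbolic.
- An anisotropic form that becomes hyperbolic over its own function field is similar to a Pfister form.

**(R2)** In characteristic 0, the kernel of $e_3\colon I^3k\to H^3(k,\mathbb Z/2)$ is $I^4k$ (Merkurjev–Suslin, Rost; see [OVV]). A 16-dimensional form in $I^4k$ is similar to a Pfister form (Arason–Pfister). A 20-dimensional form in $I^4k$ is isotropic (Hoffmann [H]).

**(R3)** In characteristic 0, a homomorphism of simply connected absolutely simple groups with Rost multiplier 1 preserves Rost invariants [GMS, Part II]. Let $h_0,h$ be hermitian forms over a quadratic extension, of the same rank and determinant. The Rost invariant of the $\mathrm{SU}(h_0)$-torsor defined by $h$ is $e_3(q_h-q_{h_0})$, where $q_h(v)=h(v,v)$ [KMRT, 31.44].

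**(R4)** Let $\operatorname{char}k=p>0$, and let $O$ be a complete discrete valuation ring of characteristic 0 with uniformizer $p$ and residue field $k$. The Rost invariants of the two fibres of an $O$-group of type $E_8$ have the same order. Indeed, by Gille [Gi, Théorème 2], they correspond, up to an automorphism, under an injective lifting map on $H^3$.

**(R5)** Let $\operatorname{char}k=0$ and let $r(G)$ have odd order. The Chow motive with $\mathbb Z_2$-coefficients of the variety of Borel subgroups of $G$ has a direct summand that is geometrically a sum of two Tate motives [S, Lemma 8.5]. This comes from the $J$-invariant of [PSZ] and does not depend on the construction of $u$.

**(R6)** On a smooth variety, the gcd of the degrees of closed points equals the gcd of the degrees of closed points with separable residue field [GLL, Theorem 9.2].

Over a finite field, all groups of type $E_8$ are split and all 5-fold Pfister forms are hyperbolic, so the theorems are trivial. **From now on $k$ is infinite.**

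## 2. Hermitian forms

In §§2–5 we fix a separable quadratic field extension $K/k$, with conjugation $x\mapsto\bar x$ and norm $N$. Hermitian forms are over $K/k$ and are nondegenerate. Each has a diagonalization $\langle a_1,\dots,a_m\rangle$ with $a_i\in k^\times$. The entries matter only modulo norms, and squares are norms. The determinant lies in $k^\times/N(K^\times)$.

Write $D(h)$ for the set of nonzero values $h(v,v)$. Write $q_h$ for the quadratic form $v\mapsto h(v,v)$ over $k$, called the trace form of $h$.

Jacobson's theorem says that $h\cong h'$ if and only if $q_h\cong q_{h'}$. It holds in every characteristic: split off a common value $\langle a\rangle$, cancel $aN$ from the trace forms, and use induction. Hence Witt cancellation holds for hermitian forms. We also use two elementary facts:

$$e\in D\langle x,y\rangle\ \Longrightarrow\ \langle x,y\rangle\cong\langle e,exy\rangle,\tag{2.1}$$

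$$e\in D(f\perp g),\ f,g\ne0\ \Longrightarrow\ e\in D\langle x,y\rangle\text{ for some }x\in D(f),\ y\in D(g).\tag{2.2}$$

An $m$-fold *hermitian Pfister form* is a form

$$P(b_1,\dots,b_m)=\langle1,b_1\rangle\otimes\cdots\otimes\langle1,b_m\rangle .$$

Its trace form is an $(m+1)$-fold Pfister form, so hermitian Pfister forms are round. Conversely, for $m\geq1$, every $(m+1)$-fold Pfister form that is hyperbolic over $K$ is such a trace form. This follows from (R1) in the anisotropic case, and we take $b_1=-1$ otherwise. The pure part $\phi^\circ$ of a hermitian Pfister form $\phi$ is defined by $\phi=\langle1\rangle\perp\phi^\circ$.

Let $\approx$ be the equivalence relation on $(k^\times)^m$ generated by two operations:

- (i) multiply one entry by a nonzero value of the hermitian Pfister form on the other entries;
- (ii) replace two entries $x,y$ by $x',y'$, where $P(x,y)\cong P(x',y')$.

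Both operations preserve the isometry class of $P(b_1,\dots,b_m)$. The next lemma is the hermitian version of the chain equivalence theorem of Elman and Lam [EL], with their proof.

**Lemma 2.1.**

*(a) If $e\in D\big(P(b_1,\dots,b_i)\otimes P(c_1,\dots,c_j)^\circ\big)$, then*
$$(b_1,\dots,b_i,c_1,\dots,c_j)\approx(b_1,\dots,b_i,e,c_2',\dots,c_j')$$
*for some $c_2',\dots,c_j'$.*

*(b) Two $m$-tuples that define isometric hermitian Pfister forms are equivalent under $\approx$.*

*(c) A 3-fold hermitian Pfister form containing $\langle1,s,t\rangle$ is isometric to $P(s,t,w)$ for some $w$.*

*Proof.* (a) For $j=1$ this is operation (i). For $j>1$, put $\tau=P(b_1,\dots,b_i)$ and $\gamma=P(c_1,\dots,c_{j-1})$. Then $e$ is a value of $(\tau\otimes\gamma^\circ)\perp c_j(\tau\otimes\gamma)$. By (2.2), $e\in D\langle x,y\rangle$ with $x\in D(\tau\otimes\gamma^\circ)$ and $y\in c_jD(\tau\otimes\gamma)$.

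Use (i) to replace $c_j$ by $y$. By induction, replace $(c_1,\dots,c_{j-1})$ by a tuple beginning with $x$. Finally $P(x,y)\cong P(e,xy)$ by (2.1), so (ii) applies.

(b) Suppose that the tuples agree in the first $i<m$ entries. Cancel the hermitian Pfister form on those entries. The next entry $e$ of the second tuple then satisfies the hypothesis of (a) for the first tuple. So we can make $i+1$ entries agree.

(c) By (a), the form is isometric to some $P(s,c_1,c_2)$. Cancelling $\langle1,s\rangle$ gives $t\in D(P(s)\otimes P(c_1,c_2)^\circ)$. Apply (a) again. ∎

Let $\mathcal H$ be the set of isometry classes of hermitian forms of rank 9 and trivial determinant.

**Definition.** A *switch* is a replacement

$$f\perp g\ \longmapsto\ f\perp ng,\qquad \operatorname{rank}f=3,\quad\operatorname{rank}g=6,\quad n\in D\langle1,\det f\rangle .$$

Switches preserve $\mathcal H$, and repeating a switch undoes it. Write $h\sim h'$ if $h$ and $h'$ are connected by switches.

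A form $h\in\mathcal H$ is *special* if it is isometric to

$$S(c,s,t,w)=\langle1\rangle\perp cP(s,t,w)$$

for some $c,s,t,w\in k^\times$. In that case put $\pi(h)=P(c,s,t,w)$.

The form $\pi(h)$ is well defined. Indeed, write $\phi=P(s,t,w)$. Then $h$ determines $c\phi$ by cancellation, and $c\phi$ determines $\phi$ by roundness. So $h$ determines $\pi(h)=\phi\perp c\phi$.

The following proposition is the key computation.

**Proposition 2.2.** *Let $h,h'\in\mathcal H$ with $h$ special. Then $h\sim h'$ if and only if $h'$ is special and $\pi(h')\cong\pi(h)$.*

*Proof.* *Only if.* It suffices to treat one switch. Let
$$h=f\perp g\cong\langle1\rangle\perp c\phi,\qquad n\in D\langle1,\det f\rangle,$$
with $\phi$ a 3-fold hermitian Pfister form. By (2.2) and (2.1), we can write
$$f=\langle x\rangle\perp f_1,\qquad g=\langle y\rangle\perp g_1,\qquad\langle x,y\rangle\cong\langle1,xy\rangle .$$
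Cancellation gives $c\phi\cong\langle xy\rangle\perp f_1\perp g_1$. By roundness we may assume that $c=xy$.

Write $f_1=c\langle s,t\rangle$. Then $\phi\cong\langle1,s,t\rangle\perp cg_1$, so $\phi\cong P(s,t,w)$ for some $w$ by Lemma 2.1(c). Put $\psi=P(s,t)$. Cancellation gives $g_1\cong\langle cst\rangle\perp cw\psi$. Hence
$$\det f=xst,\qquad g\cong y\langle1,xst\rangle\perp cw\psi .$$
Since $n$ is a value of the round form $\langle1,xst\rangle$, we obtain
$$f\perp ng\ \cong\ \langle x,y\rangle\perp c\langle s,t,st\rangle\perp cnw\psi\ \cong\ S(c,s,t,nw).$$
So $f\perp ng$ is special.

Moreover $x\in D\langle1,c\rangle$. Therefore $\langle1,xst\rangle$ is a subform of $\langle1,c\rangle\perp st\langle1,c\rangle$, and hence of $P(c,s,t)$. Thus $n\in D(P(c,s,t))$, and $P(c,s,t,nw)\cong P(c,s,t,w)$.

*If.* With $\psi=P(s,t)$, write
$$S(c,s,t,w)=c\langle1,s,t\rangle\perp\big(\langle1,cst\rangle\perp cw\psi\big).$$
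Switch with $f=c\langle1,s,t\rangle$ and $n=cst$. Since $st\psi\cong\psi$, the result is
$$\langle1\rangle\perp c\psi\perp w\psi .$$
This is symmetric in $c$ and $w$. So the $\sim$-class of $S(c,s,t,w)$ is invariant under all permutations of the four arguments.

Operation (i) applied to $c$, and operation (ii) applied to $s,t$, do not change the isometry class of $S(c,s,t,w)$. By symmetry, its $\sim$-class is invariant under all operations (i) and (ii). Lemma 2.1(b) finishes the proof. ∎

## 3. A chain lemma for split groups

This section extends Witt's chain equivalence theorem from hermitian matrices to $E_8$. The idea of describing groups split by a quadratic extension by structure constants, and of changing these one root at a time, appears in Chernousov's work [C, §§3–4], where it is applied to $F_4$. We give a self-contained version valid in all characteristics.

Let $\mathbf G$ be either $\mathrm{SL}_9$ or the split group of type $E_8$. Both are simply connected. Fix a split maximal torus $T$ and opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Let $\Omega=U^-TU$ be the big cell.

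A Chevalley basis gives a homomorphism $\varphi_\alpha\colon\mathrm{SL}_2\to\mathbf G$ for each root $\alpha$. Put
$$x_\alpha(s)=\varphi_\alpha\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad\alpha^\vee(n)=\varphi_\alpha\begin{pmatrix}n&0\\0&n^{-1}\end{pmatrix}.$$
The Chevalley involution composed with inversion is an anti-automorphism $g\mapsto g^{\mathsf T}$ of order 2, defined over $\mathbb Z$. It fixes $T$ pointwise and satisfies $\varphi_\alpha(m)^{\mathsf T}=\varphi_\alpha(m^{\mathsf T})$. For $\mathrm{SL}_9$ we make the usual choices, so that it is the matrix transpose.

For $g\in\mathbf G(K)$ put $g^*=\bar g^{\mathsf T}$. Call $z\in\mathbf G(K)$ *hermitian* if $z^*=z$. Call $z$ and $gzg^*$ *congruent*. Every element of $T(k)$ is hermitian. A *move* on $T(k)$ is a replacement
$$d\longmapsto\alpha^\vee(n)\,d,\qquad\alpha\text{ a root},\quad n\in D\langle1,\alpha(d)\rangle .$$
This multiplies $\alpha(d)$ by $n^2$, so the inverse of a move is a move.

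**Lemma 3.1.** *Every hermitian element is congruent to an element of $T(k)$. Two elements of $T(k)$ are congruent if and only if they are connected by moves.*

*Proof.* Let $R$ denote Weil restriction from $K$ to $k$. The variety $R\mathbf G$ is rational and $k$ is infinite, so every nonempty open subset of $R\mathbf G$ has a $k$-point.

*Step 1: diagonalization.* By uniqueness of the decomposition in $\Omega$, a hermitian $z\in\Omega(K)$ can be written uniquely as
$$z=v\,\delta(z)\,v^*,\qquad v\in U^-(K),\quad\delta(z)\in T(k).$$

Now let $z$ be any hermitian element. The condition $yzy^*\in R\Omega$ defines an open subset of $R\mathbf G$. Over $K$ we have $R\mathbf G\cong\mathbf G\times\mathbf G$, and the condition becomes
$$y_1zy_2^{\mathsf T}\in\Omega\quad\text{and}\quad y_2\bar zy_1^{\mathsf T}\in\Omega .$$
These are two nonempty open conditions on an irreducible variety. So the open subset is nonempty and has a $k$-point. This proves the first assertion.

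*Step 2: rank one.* Let $d\in T(k)$, $a=\alpha(d)$ and $\Delta=\operatorname{diag}(a,1)$. For $m\in\mathrm{SL}_2(K)$ with first row $(x,y)$, we have
$$\varphi_\alpha(m)\,d\,\varphi_\alpha(m)^*=\varphi_\alpha\big(m\Delta\bar m^{\mathsf T}\Delta^{-1}\big)\,d.\tag{3.1}$$
The upper left entry of $m\Delta\bar m^{\mathsf T}\Delta^{-1}$ is $n=N(x)+a^{-1}N(y)$. The nonzero elements of this shape are exactly the elements of $D\langle1,a\rangle$.

If $n\neq0$, choose $\big(-\bar y/(an),\ \bar x/n\big)$ as the second row of $m$. Then (3.1) equals $\alpha^\vee(n)d$. So moves preserve congruence classes.

Now let $\alpha$ be simple and $m$ arbitrary. By the Bruhat decomposition, (3.1) lies in $\Omega$ exactly when $n\ne0$. In that case its image under $\delta$ is $\alpha^\vee(n)d$.

*Step 3: the effect of generators.* Let $z=vdv^*\in\Omega(K)$ be hermitian, with $d=\delta(z)$. Let $\alpha$ be simple, and suppose that $z'=x_\alpha(s)zx_\alpha(s)^*$ also lies in $\Omega$.

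The group $\varphi_\alpha(\mathrm{SL}_2)$ normalizes the subgroup of $U^-$ generated by the negative root groups other than that of $-\alpha$. Hence $x_\alpha(s)v=v'\varphi_\alpha(m)$ with $v'\in U^-(K)$ and $m\in\mathrm{SL}_2(K)$. By Step 2, $\delta(z')$ is obtained from $\delta(z)$ by one move.

Next let $b\in B^-(K)$ have torus component $\prod_i\alpha_i^\vee(t_i)$, where the $\alpha_i$ are the simple roots. Then $bzb^*\in\Omega$, and
$$\delta(bzb^*)=\prod_i\alpha_i^\vee(N(t_i))\,\delta(z).$$
This too is obtained from $\delta(z)$ by moves.

*Step 4: general position.* Let $\beta_1,\dots,\beta_\ell$ be the sequence of simple roots in a reduced expression for the longest element of the Weyl group. The morphism
$$\mu\colon B^-\times\mathbb A^\ell\to\mathbf G,\qquad(b,s)\mapsto b\,x_{\beta_\ell}(s_\ell)\cdots x_{\beta_1}(s_1),$$
is birational. Indeed, modulo $B^-$ it is an open chart of the Bott–Samelson resolution of $B^-\backslash\mathbf G$ [BK, §2.2]. Hence $R\mu$ is birational.

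Fix $d\in T(k)$ and put $y_j=x_{\beta_j}(s_j)\cdots x_{\beta_1}(s_1)$. The conditions $y_jdy_j^*\in R\Omega$ for $1\le j\le\ell$ define an open subset $W_d$ of $R(B^-\times\mathbb A^\ell)$. It is nonempty, since it contains the points with $s=0$.

By birationality, there is a nonempty open $V_d\subset R\mathbf G$ whose $k$-points all lift to $W_d(k)$. By Step 3, for every $y\in V_d(k)$ the element $ydy^*$ lies in $\Omega$, and $\delta(ydy^*)$ is connected to $d$ by moves.

Finally, suppose that $d'=gdg^*$ with $d,d'\in T(k)$. Choose a $k$-point $y$ of $V_d\cap V_{d'}g$, and write $y=y'g$. Then $ydy^*=y'd'y'^*$. So both $d$ and $d'$ are connected by moves to $\delta(ydy^*)$. ∎

## 4. Groups of type E₈ split by K

Now let $\mathbf G$ be split of type $E_8$. It has trivial centre, and all its automorphisms are inner. So every automorphism of $\mathbf G_K$ that is semilinear for the conjugation of $K$ has the form
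$$\theta_z\colon g\mapsto z(g^*)^{-1}z^{-1}$$
for a unique $z\in\mathbf G(K)$. It is an involution exactly when $z$ is hermitian. Conjugating $\theta_z$ by the inner automorphism of $g$ gives $\theta_{gzg^*}$.

Let $G_z$ be the $k$-group obtained by Galois descent from $\theta_z$. Then $z\mapsto G_z$ is a bijection from congruence classes of hermitian elements to isomorphism classes of groups of type $E_8$ split by $K$.

We use the $A_8$ model of the root lattice, which is the character group of $T$:
$$Q=\Big\{x\in\mathbb Z^9:\ \sum x_i\equiv0\bmod3\Big\}\Big/\mathbb Z(1,\dots,1),\qquad(x,y)=\sum x_iy_i-\tfrac19\sum x_i\sum y_i .$$
The roots are the $e_i-e_j$ with $i\neq j$, and the $\pm e_I$, where $e_I=\sum_{i\in I}e_i$ and $|I|=3$.

The maps $\varphi_{e_i-e_{i+1}}$ define a homomorphism $\iota\colon\mathrm{SL}_9\to\mathbf G$. It commutes with $*$, since it does so on generators. A character $x\in Q$ takes the value $\prod a_i^{x_i}$ on $\iota(\operatorname{diag}(a_1,\dots,a_9))$.

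Every $h\in\mathcal H$ has a Gram matrix of determinant 1, which we also denote by $h$. Two such matrices are congruent under $\mathrm{SL}_9(K)$. Indeed, a change of basis between them has determinant of norm 1, and the unitary group of $h$ contains elements with any given determinant of norm 1. We may therefore define
$$G(h)=G_{\iota(h)}.$$

**Theorem 4.1.** *The map $h\mapsto G(h)$ induces a bijection from $\mathcal H/\!\sim$ onto the set of isomorphism classes of $k$-groups of type $E_8$ split by $K$.*

*Proof.* For $d\in T(k)$, let $a_i$ be the value of the character $3e_i$ at $d$, and put $h_d=\langle a_1,\dots,a_9\rangle$. Then $\prod a_i=1$, and
$$\iota(\operatorname{diag}(a_1,\dots,a_9))=d^3=d\,d\,d^*.$$
Hence $G_d\cong G(h_d)$. With Lemma 3.1, this proves surjectivity. Also, if $d=\iota(\operatorname{diag}(b_1,\dots,b_9))$, then
$$h_d=\langle b_1^3,\dots,b_9^3\rangle\cong\langle b_1,\dots,b_9\rangle.\tag{4.1}$$

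A move $d\mapsto\alpha^\vee(n)d$ multiplies $a_m$ by $n^{(3e_m,\alpha)}$. There are two cases.

- Let $\alpha=e_i-e_j$. Modulo squares, $\alpha(d)$ equals $a_ia_j$, and the move multiplies $a_i$ and $a_j$ by $n\in D\langle1,a_ia_j\rangle$. The other entries are unchanged. By roundness, the isometry class of $h_d$ is unchanged.
- Let $\alpha=\pm e_I$. Modulo squares, $\alpha(d)$ equals $\prod_{i\in I}a_i$. The number $(3e_m,e_I)$ is $2$ for $m\in I$ and $-1$ for $m\notin I$. So the move acts on $h_d$ as the switch with $f=\langle a_i\rangle_{i\in I}$ and scalar $n$.

Suppose that $G(h)\cong G(h')$, and choose diagonal Gram matrices of determinant 1. By Lemma 3.1, $\iota(h)$ and $\iota(h')$ are connected by moves. By (4.1) and the two cases above, $h\sim h'$.

Conversely, diagonalizing $f$ and $g$ and using (4.1) shows that every switch comes from a move of the second kind. So switches preserve the isomorphism class of $G(h)$. ∎

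Let $h_0=\langle-1,1,-1,1,-1,1,-1,1,1\rangle$. Then $h_0\cong S(1,-1,1,1)$, so $h_0$ is special and $\pi(h_0)$ is hyperbolic.

**Lemma 4.2.** *The group $G(h_0)$ is split.*

*Proof.* The eight roots
$$e_{2i-1}-e_{2i},\qquad e_{2i-1}+e_{2i}+e_9\qquad(1\le i\le4)$$
are pairwise orthogonal, and each takes the value $-1$ on $\iota(h_0)$. For each of them, (3.1) shows that $\varphi_\alpha$ descends to a homomorphism $\mathrm{SU}\langle-1,1\rangle\cong\mathrm{SL}_2\to G(h_0)$. The eight images commute, since the root system is simply laced. So there is a homomorphism $\mathrm{SL}_2^8\to G(h_0)$ with finite kernel, and $G(h_0)$ contains a split torus of rank 8. ∎

**Corollary 4.3.** *Let $h$ be special and let $M/k$ be any field extension. Then $G(h)_M$ is split if and only if the 5-fold Pfister form $q_{\pi(h)}$ is hyperbolic over $M$.*

*Proof.* If $K$ embeds in $M$ over $k$, both conditions hold. Otherwise, work with the quadratic extension $K\otimes_kM$ of $M$. By Theorem 4.1 and Lemma 4.2, $G(h)_M$ is split if and only if $h_M\sim(h_0)_M$. By Proposition 2.2, this holds if and only if $\pi(h)_M$ is hyperbolic. ∎

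**Remark 4.4.** Take $K/k=\mathbb Q(i)/\mathbb Q$ and $h=S(1,1,1,1)$. Then $G(h)$ is compact over $\mathbb R$. By the Hasse principle [PR, Chapter 6], it is the only $\mathbb Q$-group of type $E_8$ with this property. The form $q_{\pi(h)}$ is the sum of 32 squares. So Corollary 4.3 answers Serre's question in both directions, without using (R2)–(R6).

## 5. The Rost invariant of G(h)

**Proposition 5.1.** *Let $h\in\mathcal H$. If $h$ is special, then $r(G(h))=0$. If $r(G(h))$ has odd order, then $h$ is special.*

*Proof.* *Characteristic 0.* The map $\iota$ descends to a homomorphism from $\mathrm{SU}(h_0)$ to the split group $G(h_0)$. Its Rost multiplier is 1, because both root systems are simply laced and $\iota$ sends coroots to coroots.

The cocycle of $\operatorname{Gal}(K/k)$ with value $hh_0^{-1}$ represents $h$ in $H^1(k,\mathrm{SU}(h_0))$. Its image under $\iota$ twists $G(h_0)$ into $G(h)$. By (R3),
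$$r(G(h))=e_3(q_h-q_{h_0})=e_3\big(q_{h\perp\langle-1\rangle}\big).\tag{5.1}$$

If $h=\langle1\rangle\perp c\phi$ is special, the last form is Witt equivalent to $cq_\phi\in I^4k$. So $r(G(h))=0$.

Conversely, suppose that $r(G(h))$ has odd order. Then (5.1) is zero, so the 20-dimensional form $q_{h\perp\langle-1\rangle}$ lies in $I^4k$. It is isotropic by (R2). Hence
$$h\perp\langle-1\rangle\cong\langle1,-1\rangle\perp g,$$
where $g$ has rank 8 and $q_g\in I^4k$. By (R2), $q_g$ is similar to a 4-fold Pfister form. That Pfister form is hyperbolic over $K$, so it is the trace form of a 3-fold hermitian Pfister form $\phi$. Thus $g\cong c\phi$ for some $c$. Cancellation gives $h\cong\langle1\rangle\perp c\phi$.

*Characteristic $p>0$.* Take $O$ as in (R4), with fraction field $F$. Let $F'/F$ be the unramified quadratic extension with residue field $K$, and let $O'$ be its ring of integers.

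Represent $h$ by a diagonal matrix of determinant 1, and lift it to a diagonal matrix $\tilde h\in\mathrm{SL}_9(O)$. Descent along $O'/O$ by $\theta_{\iota(\tilde h)}$ gives an $O$-group with fibres $G(\tilde h)$ and $G(h)$. By (R4), their Rost invariants have the same order.

A special form has a diagonal Gram matrix of determinant 1 of the shape
$$\big\langle c^{-8}(stw)^{-4}\big\rangle\perp cP(s,t,w).\tag{5.2}$$
If $h$ is special, lifting $c,s,t,w$ gives a special $\tilde h$. Hence $r(G(h))=0$.

Conversely, suppose that $r(G(h))$ has odd order. Then $\tilde h$ is special over $F$. By Lemma 3.1 for $\mathrm{SL}_9$, it is connected by moves to a matrix of shape (5.2) over $F$.

Define a homomorphism $\lambda\colon F^\times\to k^\times$ by $\lambda(p^mv)=v\bmod p$ for $v\in O^\times$. It sends norms from $F'$ to norms from $K$, since $p$ is a uniformizer of $F'$. We claim that
$$n\in D\langle1,b\rangle\ \Longrightarrow\ \lambda(n)\in D\langle1,\lambda(b)\rangle .$$
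Write $n=n_1+n_2$ with $n_1=N(x)$ and $n_2=bN(y)$. There are three cases.

- If one summand is zero, or the two valuations differ, then $\lambda(n)$ equals some $\lambda(n_i)$.
- If the valuations are equal and $\lambda(n_1)+\lambda(n_2)\ne0$, then $\lambda(n)=\lambda(n_1)+\lambda(n_2)$.
- Otherwise $\langle1,\lambda(b)\rangle$ is isotropic, so it represents every element of $k^\times$.

The claim follows in each case.

Thus applying $\lambda$ to the diagonal entries carries moves over $F$ to moves over $k$. It sends $\tilde h$ to $h$ and preserves the shape (5.2). Moves for $\mathrm{SL}_9$ preserve isometry classes, so $h$ is special. ∎

## 6. Proofs of the main theorems

The extension $K$ is no longer fixed. Let $\mathcal E(k)$ be the set of isomorphism classes of groups of type $E_8$ that have Rost invariant of odd order and are split by a separable extension of degree at most 2.

**Proposition 6.1.** *Every $G\in\mathcal E(k)$ has $r(G)=0$, and there is a unique 5-fold Pfister form $q(G)$ such that, for all extensions $M/k$,*
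$$G_M\text{ is split}\iff q(G)_M\text{ is hyperbolic}.\tag{6.1}$$
*The map $G\mapsto q(G)$ is a bijection from $\mathcal E(k)$ onto the set of isometry classes of 5-fold Pfister forms. It is compatible with field extensions.*

*Proof.* If $G$ is split, take $q(G)$ hyperbolic. Otherwise, choose a separable quadratic extension $K$ that splits $G$. By Theorem 4.1 and Proposition 5.1, $G\cong G(h)$ with $h$ special, and $r(G)=0$. By Corollary 4.3, the form $q(G)=q_{\pi(h)}$ satisfies (6.1).

By (R1), condition (6.1) determines $q(G)$. In particular, $q(G)$ does not depend on $K$ or $h$, and it is compatible with field extensions.

Every anisotropic 5-fold Pfister form is the trace form of some $P(c,s,t,w)$ over some $K$. It then equals $q(G)$ for $G=G(S(c,s,t,w))$, which lies in $\mathcal E(k)$ by Proposition 5.1. So the map is surjective.

Suppose that $q(G)\cong q(G')$. By (6.1), $G$ and $G'$ have the same splitting fields. If they are not split, they are therefore split by the same $K$. Write $G=G(h)$ and $G'=G(h')$ with $h,h'$ special over $K$. Then $\pi(h)\cong\pi(h')$ by Jacobson's theorem. Proposition 2.2 gives $h\sim h'$, and Theorem 4.1 gives $G\cong G'$. ∎

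We define $q\mapsto E(q)$ to be the inverse bijection. This proves Theorem A(1).

**Lemma 6.2.** *If $r(G)$ has odd order, there is a separable extension $L/k$ of odd degree with $G_L\in\mathcal E(L)$.*

*Proof.* Let $X$ be the variety of Borel subgroups of $G$. An extension of $k$ splits $G$ exactly when $X$ has a point over it. We first show that $X$ has a closed point of degree not divisible by 4.

In characteristic 0, let $\rho\in\mathrm{CH}_{\dim X}(X\times X)\otimes\mathbb Z_2$ be the projector given by (R5). Its pull-back along the diagonal is a zero-cycle with coefficients in $\mathbb Z_2$. Since $X_{\bar k}$ is cellular, the degree of this cycle is the trace of $\rho$ on $\mathrm{CH}(X_{\bar k})\otimes\mathbb Z_2$. That trace is 2. So some closed point has degree not divisible by 4.

In characteristic $p$, take $O$ as in (R4), with fraction field $F$. Since $\mathbf G$ is smooth and $O$ is complete, $G$ lifts to an $O$-group of type $E_8$. By (R4) and the case just treated, its generic fibre is split by an extension $F_1/F$ of degree not divisible by 4. The scheme of Borel subgroups is proper, so $X$ has a point over the residue field of $F_1$. The degree of that field over $k$ divides $[F_1:F]$, as required.

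By (R6), $G$ is therefore split by a separable extension $k_1/k$ of degree not divisible by 4. In a Galois closure of $k_1$, let $L$ be the fixed field of a Sylow 2-subgroup. Then $[L:k]$ is odd, and $k_1\otimes_kL$ is a product of separable extensions of $L$ of 2-power degree. The sum of their degrees is not divisible by 4, so one of them has degree at most 2. It splits $G_L$. ∎

The next lemma is a form of Rost's descent theorem for Pfister forms [R]. We include a proof that covers characteristic 2.

**Lemma 6.3.** *Let $L/k$ be separable of odd degree, and let $q'$ be a 5-fold Pfister form over $L$. Suppose that the scalar extensions of $q'$ along the two maps $i_1,i_2\colon L\to L\otimes_kL$ are isometric. Then $q'\cong q_L$ for a 5-fold Pfister form $q$ over $k$.*

*Proof.* We may assume that $q'$ is anisotropic. Write $L=k(\xi)$. Let $\sigma\colon L\to k$ be the linear form with $\sigma(1)=1$ and $\sigma(\xi^j)=0$ for $0<j<[L:k]$. Since the degree is odd, the Scharlau transfer $\sigma_*\langle1\rangle$ equals $\langle1\rangle$ in the Witt ring of bilinear forms [EKM, §20].

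Base change, the hypothesis and the projection formula give, in turn,
$$(\sigma_*q')_L\cong(\sigma\otimes1)_*(i_1^*q')\cong(\sigma\otimes1)_*(i_2^*q')\cong(\sigma_*\langle1\rangle)_L\otimes q'.$$
The last form is Witt equivalent to $q'$. Let $q_0$ be the anisotropic part of $\sigma_*q'$. By Springer's theorem, $(q_0)_L$ is anisotropic, so $(q_0)_L\cong q'$.

It follows that $q_0$ is hyperbolic over the function field $L(q_0)$, which has odd degree over $k(q_0)$. By Springer's theorem, $q_0$ is hyperbolic over $k(q_0)$. By (R1), it is similar to a Pfister form $q$. The Pfister forms $q_L$ and $q'$ are similar, so they are isometric by roundness. ∎

*Proof of Theorem A(2).* Choose $L$ as in Lemma 6.2, and write $G_L\cong E(q')$. Let $M$ be a field factor of $L\otimes_kL$. Since $G$ is defined over $k$, both scalar extensions of $q'$ to $M$ correspond to the group $G_M$. They are isometric by Proposition 6.1. Lemma 6.3 gives a Pfister form $q_G$ over $k$ with $(q_G)_L\cong q'$. Hence $G_L\cong E(q_G)_L$.

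For uniqueness, suppose that $G$ becomes isomorphic to $E(q_1)$ over $L_1$ and to $E(q_2)$ over $L_2$, both of odd degree. The algebra $L_1\otimes_kL_2$ has odd dimension, so it has a residue field of odd degree over $k$. Over that field $q_1$ and $q_2$ are isometric, by part (1). Springer's theorem gives $q_1\cong q_2$. ∎

For any extension $M/k$, the algebra $L\otimes_kM$ has a residue field of odd degree over $M$. Uniqueness therefore gives
$$q_{G_M}\cong(q_G)_M.\tag{6.2}$$

*Proof of Theorem A(3).* Choose a separable extension $K/k$ of degree at most 2 over which $q_G$ is hyperbolic. By hypothesis, there is a tower of separable quadratic extensions $K=K_0\subset K_1\subset\dots\subset K_m$ such that $K_m$ splits $G$.

Suppose that $K_i$ splits $G$, with $i\geq1$. Then $G_{K_{i-1}}\in\mathcal E(K_{i-1})$. By (6.2), this group is $E((q_G)_{K_{i-1}})$, which is split. Descending induction shows that $K$ splits $G$. Hence $G\in\mathcal E(k)$, and $G\cong E(q_G)$. ∎

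*Proof of Theorem B.* If $G$ and $G'$ are isomorphic over an extension of odd degree, then $q_G\cong q_{G'}$ by (6.2) and Springer's theorem. Conversely, suppose that $q_G\cong q_{G'}$. As in the uniqueness argument above, both groups become isomorphic to $E(q_G)$ over a common extension of odd degree. This proves (2). Part (1) follows from (2) and (6.2) by comparing $G_M$ with the split group.

For (3), if $q_G$ is hyperbolic then $u(G)=0$ by (1) and (1.1). Otherwise, the same two statements show that $u(G)$ is a nonzero element of the kernel of
$$H^5(k,\mathbb Z/2)\to H^5(k(q_G),\mathbb Z/2).$$
This kernel is $\{0,e_5(q_G)\}$ by [OVV, Theorem 2.1]. So $u(G)=e_5(q_G)$. The last assertion follows from (2), since $e_5$ is injective on isometry classes of 5-fold Pfister forms. ∎

## 7. Consequences

Throughout this section, $G$ has type $E_8$ and $r(G)$ has odd order.

Let $\kappa_G$ be the reduced Killing form on $\operatorname{Lie}G$. It is the twist of the integral quadratic form $\frac1{120}\operatorname{tr}(\operatorname{ad}(x)^2)$ on the Chevalley lattice. The following formula was obtained in [GS] for the Tits construction in characteristic 0.

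**Corollary 7.1.** *Let $\operatorname{char}k\neq2$, and write $q_G=\langle1\rangle\perp q_G^\circ$. Then $\kappa_G$ is the orthogonal sum of eight copies of $-q_G^\circ$.*

*Proof.* For the split group, both forms are the sum of eight squares and 120 hyperbolic planes. By Theorem A and Springer's theorem, we may otherwise assume that $G=G_d$, where $d=\iota(h)$, the matrix $h$ has shape (5.2), and $K=k(\sqrt\nu)$.

On $\operatorname{Lie}T$, the split form is $\frac12(x,x)$, which is isometric to a sum of eight squares. The descent involution acts there by $x\mapsto-\bar x$. So this part contributes eight copies of the quadratic form $\langle\nu\rangle$.

For a pair of roots $\pm\alpha$ with Chevalley basis vectors $X_{\pm\alpha}$, the split form takes the value $xy$ on $xX_\alpha+yX_{-\alpha}$. The vectors fixed by the descent involution are $xX_\alpha-\alpha(d)^{-1}\bar xX_{-\alpha}$ with $x\in K$. So the pair contributes a form isometric to $-\alpha(d)N$.

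Modulo squares, the 120 values $\alpha(d)$ are the products of two or three distinct entries of $h$. The entries are $1$ and the $cv$, where $v$ runs over the eight square-free monomials in $s,t,w$. Each $cv$ arises from one pair and seven triples. Each monomial $v\ne1$ arises from four pairs and four triples. So the roots contribute eight copies of $-q_{\pi(h)^\circ}$.

Since $q_G^\circ=\langle-\nu\rangle\perp q_{\pi(h)^\circ}$, the formula follows. ∎

**Corollary 7.2.** *Let $k_0$ be a field of characteristic not 2. Consider groups of type $E_8$ with Rost invariant of odd order over extensions of $k_0$. Their cohomological invariants with values in $H^*(-,\mathbb Z/2)$ form a free $H^*(k_0,\mathbb Z/2)$-module with basis $1$ and $G\mapsto e_5(q_G)$.*

*Proof.* Restriction to an extension of odd degree is injective on mod 2 cohomology. So every invariant takes the same value on $G$ and on $E(q_G)$. Hence $q\mapsto E(q)$ and $G\mapsto q_G$ identify these invariants with the invariants of 5-fold Pfister forms. The latter form a free module with basis $1,e_5$, by Serre [GMS, Part I, §18]. ∎

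**Corollary 7.3.** *Let $\operatorname{char}k=0$. Then $G$ becomes isomorphic, over an extension of odd degree, to a group obtained by the Tits construction over $k$.*

*Proof.* Choose a reduced Albert algebra $A$ over $k$ whose invariant $f_5(A)$ is the symbol $e_5(q_G)$. Let $G'$ be obtained by the Tits construction from $A$ and its coordinate octonion algebra. By [GS], $r(G')=0$ and $u(G')=f_5(A)$. Apply Theorem B(3). ∎
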